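\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\sE}{\mathsf E}
\newcommand{\sP}{\mathsf P}
\newcommand{\e}{\mathrm e}
\newcommand{\s}{\sigma}
\newcommand{\MM}{\mathcal M}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}

\begin{document}

\title[Ageing on exponential time scales]{Ageing in the Sherrington--Kirkpatrick and mixed $p$-spin models on exponential time scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove ageing for the random hopping dynamics of every finite mixture of Ising $p$-spin models, the Sherrington--Kirkpatrick model included. For almost every disorder, and on every exponential time scale short of equilibrium, the clock converges to a stable subordinator and the two-time correlation function to the arcsine law. The index is determined by the Parisi free energy, also when replica symmetry is broken. The result extends to dynamics whose jump chain is a rapidly mixing Glauber chain. In the replica symmetric range, the limit depends on the covariance only through its curvature at overlap $0$ and its slope at overlap $1$. The proof of this last statement combines localisation with an interpolation of Laplace transforms, a method that Bovier and Hartung developed for variable speed branching Brownian motion.
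\end{abstract}

\maketitle

\section{Introduction}

A glassy system ages if the time it takes to forget its present state is proportional to the time since it was prepared. Bouchaud \cite{Bou} accounted for this with trap models, in which the dynamics is a succession of independent, heavy-tailed waiting times. A central task in the study of spin glass dynamics is to derive this picture from a microscopic model. For the Random Energy Model, where the energies are independent, this has been done for a range of dynamics \cite{BBG,BC,MM,CW,Gay}. Much less is known when the energies are correlated.

We consider the Ising mixed $p$-spin models. On a probability space with law $\P$, let $g_{i_1\dots i_p}$ be independent standard Gaussian variables, the \emph{disorder}. For $\s\in\{-1,1\}^N$, set
\begin{equation}
H(\s)=\sum_{p=2}^{p_*}a_pN^{(1-p)/2}\sum_{i_1,\dots,i_p\le N}g_{i_1\dots i_p}\s_{i_1}\cdots\s_{i_p},\qquad \sum_{p=2}^{p_*}a_p^2=1 .
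\end{equation}
Then $\E[H(\s)H(\tau)]=N\xi(R(\s,\tau))$, where $\xi(x)=\sum_pa_p^2x^p$ and $R(\s,\tau)=\s\cdot\tau/N$ is the overlap. The Sherrington--Kirkpatrick (SK) model is the case $\xi(x)=x^2$. Let $G_0$ be the uniform probability measure, and define the partition function and the Gibbs measure by
\[
Z(b)=G_0(\e^{bH}),\qquad G_b(\s)=\e^{bH(\s)}G_0(\s)/Z(b).
\]
We write $\s^i$ for $\s$ with spin $i$ flipped, and $d_i(\s)=H(\s^i)-H(\s)$.

The dynamics is a time change of a discrete chain. Fix $0\le\beta_0<\beta$ and put $\beta_1=\beta-\beta_0$. Let $(J_k)_{k\in\Z}$ be the stationary heat-bath chain for $G_{\beta_0}$. At each step it picks $i$ uniformly and flips spin $i$ with probability $\omega(d_i(\s))$, where $\omega(y)=(1+\e^{-\beta_0y})^{-1}$. With independent mean one exponential variables $E_k$, define the \emph{clock} and the process by
\begin{equation}
S(k)=\sum_{j=0}^{k-1}E_j\e^{\beta_1H(J_j)},\qquad X(t)=J_k\quad\text{for }S(k)\le t<S(k+1).
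\end{equation}
Their law for fixed disorder is denoted by $\sP$. The process $X$ is Markov, starts from $G_{\beta_0}$, and is reversible with respect to $G_\beta$. For $\beta_0=0$ it is the \emph{random hopping dynamics}, run at half speed. The excluded endpoint $\beta_0=\beta$ is Glauber dynamics.

Ageing in these models was first proved by Ben Arous, Bovier and \v Cern\'y \cite{BBC}, for random hopping in the pure models $\xi(x)=x^p$ with $p\ge3$. They treated the time scales $\e^{\gamma N}$ with
\begin{equation}\label{bbc}
0<\gamma<\min(\beta^2,\zeta(p)\beta),
\end{equation}
and obtained a stable subordinator of index $\gamma/\beta^2$. The constant $\zeta(p)$ arises from a normal comparison estimate. Their result is in law with respect to the disorder. Bovier and Gayrard \cite{BG} strengthened it, in the same range, to convergence almost surely or in probability, depending on $p$. Subexponential scales, where the SK model is also covered and the limit is an extremal process, were studied by Ben Arous and G\"un \cite{BGu} and by Bovier, Gayrard and \v Svejda \cite{BGS}. For a landscape with logarithmic correlations, see \cite{CLMS}. On the static side, Concetti and Franchini \cite{CF} found Poisson statistics, after a disorder-dependent centring, for thinned energies of a Hamiltonian that is linear in the spins.

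As far as we know, three cases have remained open on exponential scales. The first is the SK model, and any mixture with a $2$-spin term. The second is the range beyond \eqref{bbc}, which includes all scales on which the traps lie at energies where replica symmetry is broken. The third is any jump chain that depends on the disorder. We settle the first two cases for random hopping. We also treat the third when $J$ mixes in polynomial time.

\subsection{Results}

We make one assumption on the jump chain.
\begin{itemize}
\item[(A)] There is $\kappa<\infty$ such that, almost surely, the spectral gap of $J$ is at least $N^{-\kappa}$ for all large $N$.
\end{itemize}
For random hopping the gap is $1/N$, so (A) is automatic. It also holds for every $\xi$ if $\beta_0$ is small enough \cite{ABXY,AJKPV}, and for the SK model if $\beta_0<1/(4\sqrt2)$ \cite{EKZ}.

Recall that the free energy $F(b)=\lim_NN^{-1}\log Z(b)$ exists almost surely and in mean. It is given by the Parisi formula, and it is convex and continuously differentiable \cite[Chapter 3]{Pan}. There is $\beta_c\in(0,\infty)$ such that $F(b)=b^2/2$ for $0\le b\le\beta_c$ and $F(b)<b^2/2$ for $b>\beta_c$.

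Let $V_\alpha$ be the stable subordinator with Laplace transform $\e^{-s\lambda^\alpha}$ at time $s$. Convergence of clocks refers to Skorokhod's $M_1$ topology on $D([0,\infty))$.

\begin{theorem}\label{main}
Assume (A), and let $t_N$ be deterministic with $N^{-1}\log t_N\to\gamma$. For (i) and (ii), suppose that $\beta_1F'(\beta_0)<\gamma<\beta_1F'(\beta)$, choose $b\in(\beta_0,\beta)$ with $\beta_1F'(b)=\gamma$, and set
\[
b_1=b-\beta_0,\qquad \alpha=b_1/\beta_1,\qquad I=b_1F'(b)-F(b)+F(\beta_0)>0.
\]
The following holds $\P$-almost surely.
\begin{itemize}
\item[(i)] There are numbers $r_N=\e^{NI+o(N)}$, depending on the disorder, such that $s\mapsto S(\lfloor r_Ns\rfloor)/t_N$ converges in law under $\sP$ to $V_\alpha$.
\item[(ii)] There is a deterministic $q_b<1$ such that, for all $q\in(q_b,1)$ and $\theta>0$,
\begin{equation}\label{asl}
\lim_{N\to\infty}\sP\Big(R\big(X(t_N),X((1+\theta)t_N)\big)\ge q\Big)=\frac{\sin\pi\alpha}{\pi}\int_0^{1/(1+\theta)}v^{\alpha-1}(1-v)^{-\alpha}dv .
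\end{equation}
If $b<\beta_c$, one can take $q_b=0$.
\item[(iii)] If instead $\gamma>\beta_1F'(\beta)$, then $S(\lfloor r_Ns\rfloor)/t_N\to s$ in $\sP$-probability, with $r_N=t_NZ(\beta_0)/Z(\beta)$.
\end{itemize}
\end{theorem}

Below $\beta_c$ the normalisation can be made explicit. Let $(T_k)$ be a random walk started at $0$, independent of $(E_k)$, with step law
\begin{equation}\label{nustar}
\tfrac12\delta_0+\tfrac12\nu_*,\qquad \nu_*=\mathcal N\big(-2b\xi'(1),\,4\xi'(1)\big).
\end{equation}
Set
\begin{equation}\label{K}
\Pi=\sum_{k\ge1}E_k\e^{\beta_1T_k},\qquad \KK=\frac{\Gamma(1-\alpha)}{b_1}\,\mathrm E\big[(\Pi+E_0)^\alpha-\Pi^\alpha\big].
\end{equation}

\begin{theorem}\label{weak}
Let $\beta_0=0$ and $0<b<\min(\beta,\beta_c)$. Put $t_N=\e^{\beta bN}$ and $\bar r_N=\sqrt{2\pi N}\,\e^{b^2N/2}$. Then $\bar r_N/r_N$ converges in law to $\KK\Lambda$, where
\[
\log\Lambda\sim\mathcal N(-\varsigma^2/2,\varsigma^2),\qquad \varsigma^2=-\tfrac12\log\big(1-b^2\xi''(0)\big)<\infty .
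\]
Under the joint law of disorder and dynamics, $S(\lfloor\bar r_Ns\rfloor)/t_N$ converges to $V_\alpha(\KK\Lambda s)$, with $\Lambda$ independent of $V_\alpha$.
\end{theorem}

\begin{remark}
The limit \eqref{asl} determines $\alpha$, so $b$ is unique. For $\beta_0=0$ and $b\le\beta_c$ we recover $\alpha=\gamma/\beta^2$. For $b>\beta_c$, the Parisi measure $\mu_b$ is not $\delta_0$, and $F'(b)=b\int(1-\xi)d\mu_b<b$ by \cite[Chapter 3]{Pan}. Thus $\alpha>\gamma/\beta^2$ there. The optimal constant in \eqref{bbc} is therefore $\beta_c$. Beyond it, ageing persists with a different index.
\end{remark}

\begin{remark}
If $\gamma<\beta_1F'(\beta_0)$, the first waiting time already exceeds $t_N$ with high probability. Together with (iii), this shows that the range in (i) is optimal up to its endpoints. Our results do not cover those endpoints, nor Glauber dynamics itself. For $b\ge\beta_c$ we do not identify the fluctuations of $r_N$ or the overlap between distinct traps.
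\end{remark}

\subsection{Outline of the proof}

The Gaussian comparison in the proof of Theorem \ref{weak} comes from Bovier and Hartung \cite{BH}. They showed that the extremes of variable speed branching Brownian motion, in the weak correlation regime, depend only on the two ends of the covariance function. Their method is to interpolate Laplace transforms between the given process and a solvable one with the same ends. A localisation, inserted into the derivative of the interpolation, removes pairs at intermediate distance even where second moments diverge. Theorem \ref{weak} has the same form as their result. The condition $b<\beta_c$ replaces weak correlation, $\Lambda$ replaces their martingale limit, and $\KK$ replaces their cluster constant.

Section \ref{s2} provides the localisation. In Section \ref{s3} we differentiate the Laplace transform of the clock in the number of steps, and reduce both theorems to a statement about a single trap. That statement is proved in Section \ref{s4}, one end at a time. Near overlap $1$, the energy along $J$ is compared with a random walk. Detailed balance then forces the density of states to be locally exponential. This step has no counterpart in \cite{BH}, and it is valid at every temperature. Near overlap $0$, and for $b<\beta_c$, a localised Gaussian interpolation replaces $H$ by its $2$-spin part.

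Several other tools are borrowed. The telescoping argument in Section \ref{s3} is familiar from stable limit theorems for dependent sequences \cite{DH,BJMW}. Lemma \ref{conc} uses Chatterjee's exchangeable pairs method \cite{Cha}. The overlap bound uses planting \cite{AC}; see \cite{Chen} for related results throughout the high temperature phase. Log-normal limits of the partition function go back to \cite{ALR}, and for mixed models at high temperature to \cite{BB}.

\section{Localisation}\label{s2}

We localise three things: the landscape around a deep trap, the path of $J$ after it visits one, and the overlap of two traps. Constants $c,C>0$ do not depend on $N$. In almost sure statements, the meaning of ``$N$ large'' may depend on the disorder.

Set $d_{ij}(\s)=d_i(\s^j)-d_i(\s)$ for $i\neq j$, and $d_{ii}=0$. This matrix is symmetric. Let
\[
\nu_\s=\frac1N\sum_{i=1}^N\delta_{d_i(\s)}
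\]
be the law of the energy change under a random flip. Lemmata \ref{reg}, \ref{conc} and \ref{plant} below are proved in Section \ref{s5}.

\begin{lemma}\label{reg}
There are constants $C_0$ and $\eta_1,\eta_2,\ldots>0$ such that the following holds almost surely. For $N$ large and all $\s$,
\begin{equation}\label{r1}
\sum_id_i(\s)^2\le C_0N,\qquad\sum_{i,j}d_{ij}(\s)^2\le C_0N,\qquad\|(d_{ij}(\s))\|_{\mathrm{op}}\le C_0 .
\end{equation}
For each $m$, for $N$ large and all $\s$, the measure $\nu=\nu_\s$ satisfies
\begin{equation}\label{r2}
\nu\big(A+(-\eta_m,\eta_m)\big)\le\tfrac12\quad\text{for all }A\subset[-m,m]\text{ with at most $m$ points}.
\end{equation}
\end{lemma}

Let $\MM$ be the set of probability measures on $\R$ with second moment at most $C_0$. It is compact in the bounded Lipschitz metric. By \eqref{r1}, $\nu_\s\in\MM$ and
\begin{equation}\label{slow}
\mathrm{dist}(\nu_{\s^i},\nu_\s)\le\frac2N+\frac1N\sum_j|d_{ij}(\s)|\le CN^{-1/2}.
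\end{equation}
For $b>0$, let $\MM_b$ be the set of $\nu\in\MM$ that satisfy \eqref{r2} for every $m$, and also
\begin{equation}\label{db}
\int f(y)\,\nu(dy)=\int \e^{by}f(-y)\,\nu(dy)\qquad\text{for all }f\in C^2_c(\R).
\end{equation}
This set is closed. For $\nu\in\MM_b$, the identity \eqref{db} extends to all bounded measurable $f$, and $\nu$ gives mass at most $1/2$ to any countable set.

\begin{proposition}\label{fields}
Almost surely, for every open set $O\supset\MM_b$ there is $c>0$ such that $G_b(\nu_\s\notin O)\le\e^{-cN}$ for $N$ large.
\end{proposition}

The proof rests on a concentration estimate.

\begin{lemma}\label{conc}
Let $f\in C_c^2(\R)$ and $D(\s)=\int(f(y)-\e^{by}f(-y))\nu_\s(dy)$. If \eqref{r1} holds for all $\s$, then $G_b(|D|>t)\le2\e^{-cNt^2}$ for all $t>0$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{fields}]
Each $\nu\in\MM\setminus O$ has a neighbourhood on which either \eqref{r2} fails for some fixed $m$, or the two sides of \eqref{db} differ by more than some fixed $t>0$ for some fixed $f$. Finitely many of these neighbourhoods cover $\MM\setminus O$. Those of the first kind contain no $\nu_\s$ when $N$ is large. Those of the second kind are handled by Lemma \ref{conc}.
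\end{proof}

Next we show that $J$ leaves a deep trap quickly and does not return soon. For $b>\beta_0$ and $u\in\R$, put $b_1=b-\beta_0$ and $\zeta_N=\e^{-b_1u}Z(b)/Z(\beta_0)$, so that
\begin{equation}\label{tilt}
G_{\beta_0}(\s)=\zeta_N\,\e^{-b_1(H(\s)-u)}G_b(\s).
\end{equation}

\begin{proposition}\label{paths}
Almost surely, for $N$ large, for all $u$, all $k\ge1$ and all functions $\phi$ with $0\le\phi\le\min(1,\e^{b_1(H-u)})$,
\[
\sE[\phi(J_0)\phi(J_k)]\le\e^{-c\min(k,N^{1/4})}G_{\beta_0}(\phi)+\e^{-cN}\zeta_N .
\]
\end{proposition}

\begin{proof}
The transition operator $Q$ of $J$ is an average of orthogonal projections in $L^2(G_{\beta_0})$. The left-hand side is therefore non-increasing in $k$, and we may assume $k\le N^{1/4}$.

Let $\vartheta(y)=\frac{b_1}2\tanh y$, and define the bounded Lipschitz function $\iota(y)=\omega(y)(\e^{\vartheta(y)}-1)$. For $\nu\in\MM_b$, use \eqref{db} on the negative half-line, together with $\e^{by}\omega(-y)=\e^{b_1y}\omega(y)$. This gives
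\[
\nu(\iota)=\int_{(0,\infty)}\omega(y)\big(\e^{\vartheta(y)}-1\big)\big(1-\e^{b_1y-\vartheta(y)}\big)\nu(dy)<0 .
\]
The inequality is strict because $\nu\ne\delta_0$, so that $\nu$ charges $(0,\infty)$ by \eqref{db}. By compactness, $\nu(\iota)\le-3c_0<0$ on $\MM_b$. Set
\[
B'=\{\s:\nu_\s(\iota)<-2c_0\},\qquad B=\{\s:\nu_\s(\iota)\le-c_0\}.
\]
By \eqref{tilt} and Proposition \ref{fields}, the event $J_0\notin B'$ contributes at most $\e^{-cN}\zeta_N$. If $J_0\in B'$, then $J_0,\dots,J_k\in B$ by \eqref{slow}.

It remains to bound the norm of $1_BQ1_B$. Since $\vartheta$ is odd, the weights $w(\s,\tau)=\e^{\vartheta(H(\tau)-H(\s))}$ satisfy $w(\s,\tau)w(\tau,\s)=1$. Hence
\[
2f(\s)f(\tau)\le f(\s)^2w(\s,\tau)+f(\tau)^2w(\tau,\s).
\]
For $f$ supported in $B$, reversibility now yields
\[
\langle f,Qf\rangle\le\sum_\s G_{\beta_0}(\s)f(\s)^2\big(1+\nu_\s(\iota)\big)\le(1-c_0)\langle f,f\rangle .
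\]
So the event $J_0\in B'$ contributes at most $(1-c_0)^kG_{\beta_0}(\phi^2)$.
\end{proof}

The overlap bound is needed along the interpolation of Section \ref{s42}. For $h\in[0,1]$, let $H^h$ be the Hamiltonian obtained by multiplying all terms with $p\ge3$ by $\sqrt h$. Its covariance is $N\xi_h(R)$, where
\[
\xi_h(x)=a_2^2x^2+h\tilde\xi(x),\qquad\tilde\xi(x)=\xi(x)-a_2^2x^2 .
\]
Put $w^h_b(\s)=\exp\big(bH^h(\s)-b^2N\xi_h(1)/2\big)$ and $L^h_b=G_0(w^h_b)$.

\begin{proposition}\label{overlap}
(i) For every $b>0$ there is $q_b<1$ such that, for each $q>q_b$, almost surely $G_b^{\otimes2}(R\ge q)\le\e^{-cN}$ for $N$ large.

(ii) Let $0<b<\beta_c$ and $\epsilon>0$. There is $c>0$ such that, for $N$ large and all $h\in[0,1]$,
\[
\P\Big(G_0^{\otimes2}\big(w^h_b(\s)w^h_b(\tau);\,|R(\s,\tau)|>\epsilon\big)>\e^{-cN}\Big)\le\e^{-cN}.
\]
In particular, (i) then holds with $q_b=0$.
\end{proposition}

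Fix a configuration $\s_0$, and let $\P_s$ be the law with density $w^h_s(\s_0)$. Under $\P_s$, the field $H^h$ is shifted by $sN\xi_h(R(\s_0,\cdot))$.

\begin{lemma}\label{plant}
If $0<b<b'<\beta_c$, then $\E_{b'}\log L^h_b\le o(N)$, uniformly in $h$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{overlap}]
(i) Starting from any $\s$, flip $k=\lfloor\delta N\rfloor\le N/2$ distinct uniformly chosen spins, one after another. By \eqref{r1}, each flip changes the energy on average by at least $-\sqrt{2C_0}$. Jensen's inequality gives
\[
\frac1{G_b(\s)}\ge\binom Nk\e^{-bk\sqrt{2C_0}}\ge\e^{k},
\]
provided $\delta$ is small. If $q$ is close to $1$, at most $\e^{k/2}$ configurations have overlap at least $q$ with a given one. This proves (i).

(ii) Fix $b'\in(b,\beta_c)$. For each possible overlap $x$, let $\Phi_x=\log G_0(w^h_b;R(\s_0,\cdot)=x)$. Then
\[
\E_s\Phi_x=\E\Phi_x+bsN\xi_h(x)
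\]
is affine in $s$. At $s=0$ it is at most $-Nx^2/2$, by the inequalities of Jensen and Hoeffding. At $s=b'$ it is at most $o(N)$, by Lemma \ref{plant}. Hence
\[
\E_b\Phi_x\le-(1-b/b')Nx^2/2+o(N).
\]
The variable $\Phi_x$ is a $b\sqrt N$-Lipschitz function of the disorder, and $x$ takes $N+1$ values. By Gaussian concentration there is $c_1>0$ such that the localisation event
\[
\mathcal T_{\s_0}=\big\{G_0(w^h_b;|R(\s_0,\cdot)|>\epsilon)\le\e^{-2c_1N}\big\}
\]
has $\P_b$-probability at least $1-\e^{-2c_1N}$. Thus $\Xi=\sum_\s G_0(\s)w_b^h(\s)1_{\mathcal T_\s^c}$ has mean at most $\e^{-2c_1N}$. The quantity in (ii) is at most $L^h_b\,(\Xi+\e^{-2c_1N})$. Since $\E L^h_b=1$, Markov's inequality applied to $L^h_b$ and to $\Xi$ gives the bound. For the last assertion, take $h=1$ and use the Borel--Cantelli lemma together with $L^1_b=\e^{o(N)}$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{weak}}\label{s3}

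We first reduce the theorems to Proposition \ref{trap}, which is proved in the next section. Let $b$ be as in Theorem \ref{main}, and set
\[
u=\beta_1^{-1}\log t_N=NF'(b)+o(N),\qquad W_k=E_k\e^{\beta_1(H(J_k)-u)} .
\]
Then $S(k)/t_N=\sum_{j=0}^{k-1}W_j$ and $\zeta_N=\e^{-NI+o(N)}$. Define
\[
\varphi(x)=\big(1+\e^{-\beta_1(x-u)}\big)^{-1},\qquad\phi=\varphi(H),\qquad p_N=G_{\beta_0}(\phi).
\]
The function $\phi$ is admissible in Proposition \ref{paths}. Moreover, for $\lambda\ge0$,
\begin{equation}\label{dom}
\sE\big[1-\e^{-\lambda W_k}\,\big|\,J\big]\le\max(1,\lambda)\,\phi(J_k).
\end{equation}
Let $\ell=\lceil N^{\kappa+2}\rceil$. A union bound gives $\max|H|\le CN$ for $N$ large. Hence (A) implies
\begin{equation}\label{mix}
\big|Q^k(\s,\tau)/G_{\beta_0}(\tau)-1\big|\le\e^{-N}\qquad\text{for all }\s,\tau\text{ and }k\ge\ell .
\end{equation}
The contribution of one trap to the Laplace exponent of the clock is
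\[
\psi_N(\lambda)=\sE\Big[\big(1-\e^{-\lambda W_0}\big)\exp\Big(-\lambda\sum_{k=1}^{\ell}W_{-k}\Big)\Big].
\]

\begin{proposition}\label{trap}
Assertions (i) and (ii) hold almost surely.
\begin{itemize}
\item[(i)] $p_N=\e^{-NI+o(N)}$, and $\lim_{K\to\infty}\limsup_N\,G_{\beta_0}(\phi;H\le u-K)/p_N=0$.
\item[(ii)] $\liminf_N\psi_N(1)/p_N>0$, and $\psi_N(\lambda)/\psi_N(1)\to\lambda^\alpha$ for all $\lambda\ge0$.
\item[(iii)] In the setting of Theorem \ref{weak}, $\bar r_N\psi_N(1)$ converges in law to $\KK\Lambda$.
\end{itemize}
\end{proposition}

We take $r_N=1/\psi_N(1)$, so that $1\le r_Np_N\le C$ for $N$ large. Part (i) and Proposition \ref{paths} give, uniformly in $L\ge1$,
\begin{equation}\label{anti}
\sum_{L\le k\le3\ell}\sE[\phi(J_0)\phi(J_k)]\le p_N\big(C\e^{-cL}+o(1)\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Let $\lambda(\cdot)\ge0$ be a step function on $[0,T]$, and put $\lambda_k=\lambda(k/r_N)$. Set
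\[
\LL(k)=\sE\exp\Big(-\sum_{j=0}^{k-1}\lambda_jW_j\Big).
\]
Then
\begin{equation}\label{incr}
\LL(k)-\LL(k+1)=\sE\Big[\big(1-\e^{-\lambda_kW_k}\big)\exp\Big(-\sum_{j=0}^{k-1}\lambda_jW_j\Big)\Big].
\end{equation}
By \eqref{dom}, this is always $O(p_N)$.

Suppose that $k\ge2\ell$ and that $\lambda_j$ is constant for $k-\ell\le j\le k$. This excludes only $O(\ell)$ values of $k$. By \eqref{dom} and \eqref{anti}, deleting the terms $k-2\ell\le j<k-\ell$ from \eqref{incr} costs $o(p_N)$. By \eqref{mix}, the remaining expectation is $(1+o(1))\psi_N(\lambda_k)\LL(k-2\ell)$. Also $\LL(k-2\ell)-\LL(k)=O(\ell p_N)=o(1)$. Proposition \ref{trap}(ii) therefore gives
\[
\LL(k+1)=\big(1-\lambda_k^\alpha/r_N\big)\LL(k)+\epsilon_k,\qquad\sum_{k<Tr_N}|\epsilon_k|\to0 .
\]
It follows that $\LL(\lfloor Tr_N\rfloor)\to\exp(-\int_0^T\lambda(s)^\alpha ds)$. This is convergence of the finite dimensional distributions to those of $V_\alpha$. The processes are non-decreasing and the limit has no fixed discontinuity, so convergence in $M_1$ follows \cite[Chapter 12]{Whi}.

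(ii) Almost surely, $V_\alpha$ jumps strictly over each of the levels $1$ and $1+\theta$. The probability that a single jump crosses both is the right-hand side of \eqref{asl} \cite[Chapter III]{Ber}.

For a mesh $\epsilon>0$ and a level $y\in\{1,1+\theta\}$, define $m_y$ by $V_\alpha(m_y\epsilon)\le y<V_\alpha((m_y+1)\epsilon)$. Fix an error tolerance. We can choose $T$ large and $\delta$ small such that, for all small $\epsilon$, the following holds up to that tolerance for both levels:
\begin{equation}\label{grid}
(m_y+1)\epsilon\le T,\quad V_\alpha(m_y\epsilon)<y-\delta,\quad V_\alpha((m_y+1)\epsilon)>y+\delta,\quad m_{1+\theta}\ne m_1+1 .
\end{equation}
As $\epsilon\downarrow0$, the probability of $m_1=m_{1+\theta}$ tends to the right-hand side of \eqref{asl}. These events involve finitely many values of $V_\alpha$ and have null boundaries. By (i), their probabilities are the limits of those for the rescaled clock. From now on, $m_y$ and \eqref{grid} refer to the clock.

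Let $\mathcal D=\{H>u-K\}$, and call a step $k<Tr_N$ \emph{deep} if $J_k\in\mathcal D$. Note that $1_{\mathcal D}\le(1+\e^{\beta_1K})\phi$. Fix $q'\in(q_b,q)$. We claim that, choosing first $K$ large and then $\epsilon$ small, the following hold up to the same tolerance as $N\to\infty$.
\begin{itemize}
\item[(a)] The steps $k<Tr_N$ that are not deep contribute less than $\delta$ to $\sum_kW_k$.
\item[(b)] No two deep steps $k<l$ satisfy $\sqrt N<l-k\le\epsilon r_N+1$.
\item[(c)] No two deep steps with $l-k\ge\ell$ satisfy $R(J_k,J_l)\ge q'$.
\end{itemize}
The contribution in (a) has mean at most $2(Tr_N+1)G_{\beta_0}(\phi;H\le u-K)$, which is small by Proposition \ref{trap}(i). By \eqref{anti} and \eqref{mix}, the expected number of pairs in (b) is at most $C(K)T\epsilon+o(1)$. By \eqref{mix} and \eqref{tilt}, the expected number of pairs in (c) is at most
\[
C\,T^2r_N^2\,\zeta_N^2\,\e^{2b_1K}G_b^{\otimes2}(R\ge q').
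\]
This tends to zero by Proposition \ref{overlap}, since $r_N\zeta_N=\e^{o(N)}$. The claim follows.

Assume \eqref{grid} and (a)--(c). Let $k_y$ be the step in progress at time $yt_N$. It belongs to the cell $[\lfloor m_y\epsilon r_N\rfloor,\lfloor(m_y+1)\epsilon r_N\rfloor)$. The steps of this cell up to and including $k_y$ contribute more than $\delta$ to $\sum_kW_k$, and so do those from $k_y$ onwards. By (a), $k_y$ lies between two deep steps of the cell, which may coincide. By (b), it is within $\sqrt N$ of every deep step of the cell.

If $m_1=m_{1+\theta}$, the overlap in \eqref{asl} is therefore at least $1-4/\sqrt N$. Otherwise the two cells are more than $\ell$ steps apart, and (c) shows that the overlap is at most $q'+4/\sqrt N<q$. This proves \eqref{asl}.

(iii) Choose $\delta>0$ with $\beta_1(F'(\beta)+\delta)<\gamma$, and let $v=\e^{\beta_1H}1_{\{H\le N(F'(\beta)+\delta)\}}$. Since $F$ is differentiable at $\beta$,
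\[
G_{\beta_0}(v)/G_{\beta_0}(\e^{\beta_1H})=G_\beta\big(H\le N(F'(\beta)+\delta)\big)\to1 .
\]
Convexity gives $r_N\to\infty$. So replacing $\e^{\beta_1H}$ by $v$ in $S(\lfloor r_Ns\rfloor)$ changes it by $o(t_N)$ in $L^1$, and the new sum has mean $(s+o(1))t_N$. By (A), its variance is at most
\[
(2N^\kappa+1)\,r_Ns\,G_{\beta_0}(v^2)\le(2N^\kappa+1)\,s\,t_N\max v=o(t_N^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
The first assertion is Proposition \ref{trap}(iii). The ratio $\bar r_N/r_N$ is a function of the disorder, and Theorem \ref{main}(i) holds conditionally on the disorder. The two limits are therefore joint and independent. The second assertion follows by a linear change of time.
\end{proof}

\section{Proof of Proposition \ref{trap}}\label{s4}

Parts (i) and (ii) concern overlaps near $1$ and are proved in the first subsection. Part (iii) also involves overlaps near $0$, and is proved in the second.

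\subsection{Approximation by a random walk}

We show that the law of the energy under $G_b$ is flat at scale one. For $v\in\R$, put $g(v)=G_b(v\le H<v+1)$. If $g(v)>0$, define a measure on $\R\times\MM$ by
\[
\mu_N^v=\frac1{g(v)}\sum_\s G_b(\s)\,\delta_{(H(\s)-v,\ \nu_\s)} .
\]
Throughout this subsection, we fix a disorder for which the results of Section \ref{s2} and the convergence of the free energy hold.

\begin{lemma}\label{flat}
Suppose that $g(v_N)=\e^{-o(N)}$ and that $g(v_N+j)\le\e^{|j|}g(v_N)$ for all $j\in\Z$. Then $(\mu_N^{v_N})$ is vaguely relatively compact. Every limit point has the form $dx\otimes\Theta(d\nu)$, where $\Theta$ is a probability measure on $\MM_b$.
\end{lemma}

\begin{proof}
The measures are locally uniformly bounded. Let $\mu$ be a limit point. By Proposition \ref{fields} and $g(v_N)=\e^{-o(N)}$, it is carried by $\R\times\MM_b$.

Let $f\in C_c(\R^2\times\MM)$. We have $G_b(\s^i)=\e^{bd_i(\s)}G_b(\s)$ and $d_i(\s^i)=-d_i(\s)$. The substitution $\s\mapsto\s^i$ therefore gives
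\[
\sum_{\s,i}G_b(\s)f(H-v_N,d_i,\nu_\s)=\sum_{\s,i}G_b(\s)\e^{bd_i}f(H+d_i-v_N,-d_i,\nu_{\s^i}),
\]
where $H$ and $d_i$ are evaluated at $\s$. Divide by $Ng(v_N)$ and pass to the limit, using \eqref{slow}. Then apply \eqref{db} to the right-hand side. We obtain
\[
\iint f(x,y,\nu)\,\nu(dy)\,\mu(dx,d\nu)=\iint f(x-y,y,\nu)\,\nu(dy)\,\mu(dx,d\nu).
\]
Disintegrate $\mu$ over $\nu$ into locally finite measures $\mu_\nu(dx)$. For almost every $\nu$, the last identity says that $\mu_\nu$ is invariant under translation by $\nu$-almost every $y$. The translations that preserve $\mu_\nu$ form a closed subgroup of $\R$. This subgroup has full $\nu$-measure, so it is uncountable, and hence equal to $\R$.

Thus each $\mu_\nu$ is a multiple of Lebesgue measure, and $\mu=dx\otimes\Theta$. Finally, $\mu_N^{v_N}([0,1)\times\MM)=1$ shows that $\Theta$ has mass one.
\end{proof}

The hypotheses of this lemma hold at the prescribed level $u$, with room to spare.

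\begin{lemma}\label{boot}
We have $g(u)=\e^{-o(N)}$. For each $\eta\in(0,1)$ and $N$ large, $g(u+j)\le\e^{\eta|j|}g(u)$ for all $j\in\Z$.
\end{lemma}

\begin{proof}
Since $F$ is differentiable at $b$, we have $G_b(|H-u|>\delta N)\to0$ for every $\delta>0$. So there are integers $i_N=o(N)$ with $g(u+i_N)\ge1/N$.

Let $j_N$ maximise $g(u+j)\e^{-\eta|j|}$ over $j\in\Z$, and set $v_N=u+j_N$. Then
\[
g(v_N)\ge\e^{-\eta|i_N|}/N,\qquad g(v_N+j)\le\e^{\eta|j|}g(v_N)\quad\text{for all }j.
\]
Lemma \ref{flat} applies and gives $g(v_N\pm1)/g(v_N)\to1$. If $j_N\ne0$ and $N$ is large, moving $j_N$ one step towards $0$ would increase the quantity that it maximises. Hence $j_N=0$, which proves both claims.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trap}(i) and (ii)]
Write $\mu_N=\mu_N^u$ and $z_N=\zeta_Ng(u)=\e^{-NI+o(N)}$. By \eqref{tilt}, the law of $(H-u,\nu_\s)$ under $G_{\beta_0}$ is $z_N\e^{-b_1x}\mu_N$. Let
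\[
\chi(x)=\frac{\e^{-b_1x}}{1+\e^{-\beta_1x}}\le\e^{-2\eta|x|},\qquad2\eta=\min(b_1,\beta_1-b_1,1).
\]
By Lemma \ref{boot}, $\int_{|x|\ge K}\chi\,d\mu_N\le C\e^{-\eta K}$. By Lemma \ref{flat}, it follows that
\begin{equation}\label{pz}
p_N/z_N=\int\chi\,d\mu_N\to\int_\R\chi(x)\,dx .
\end{equation}
This proves (i), so \eqref{anti} is now available.

For (ii), pass to a subsequence along which $\mu_N\to dx\otimes\Theta$. Let $\psi^L_N$ be defined like $\psi_N$, with $\ell$ replaced by a fixed $L$. By \eqref{dom} and \eqref{anti},
\begin{equation}\label{trunc}
|\psi_N(\lambda)-\psi^L_N(\lambda)|\le p_N\big(C\e^{-cL}+o(1)\big).
\end{equation}
By reversibility, $(J_{-k})_{k\ge0}$ has the same law as $(J_k)_{k\ge0}$. From a state $\s$, the next energy increment has law $\hat\nu_\s$, where
\[
\hat\nu(dy)=\omega(y)\nu(dy)+(1-\nu(\omega))\delta_0(dy).
\]
By \eqref{slow}, if $\nu_{\s_N}\to\nu$, the first $L$ increments from $\s_N$ converge in law to $\hat\nu^{\otimes L}$. The integrand of $\psi_N^L/z_N$ with respect to $\mu_N$ is dominated by $C\chi$. We may thus let $N\to\infty$, and then $L\to\infty$ by \eqref{trunc}, to get
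\[
\frac{\psi_N(\lambda)}{z_N}\to\int\Theta(d\nu)\int_\R\e^{-b_1x}\,\mathrm E\Big[\big(1-\e^{-\lambda\e^{\beta_1x}E_0}\big)\e^{-\lambda\e^{\beta_1x}\Pi}\Big]dx .
\]
Here $\Pi$ is defined by \eqref{K}, for a random walk with step law $\hat\nu$.

For $\nu\in\MM_b$, \eqref{db} gives $\int\e^{b_1y}\hat\nu(dy)=1$. Since $\hat\nu\neq\delta_0$, its mean is negative by Jensen's inequality. Hence $\Pi<\infty$ almost surely. The substitution $s=\lambda\e^{\beta_1x}$ shows that the inner integral equals $\lambda^\alpha\KK(\nu)$, where $\KK(\nu)$ is given by \eqref{K} and satisfies $0<\KK(\nu)\le\int\chi$. Therefore
\begin{equation}\label{lim}
\psi_N(\lambda)/z_N\to\lambda^\alpha\int\KK(\nu)\,\Theta(d\nu).
\end{equation}
Every subsequence has a further subsequence of this kind, so \eqref{pz} and \eqref{lim} prove (ii).
\end{proof}

\subsection{Gaussian comparison}\label{s42}

We now work in the setting of Theorem \ref{weak}. Thus $\beta_1=\beta$, $b_1=b$ and $u=bN$. Let $\bar p_N=\E p_N$. The next two lemmata are proved in Section \ref{s5}.

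\begin{lemma}\label{gaussfield}
Almost surely, every limit point of $\mu_N$ has $\Theta=\delta_{\nu_*}$, with $\nu_*$ as in \eqref{nustar}.
\end{lemma}

\begin{lemma}\label{two}
We have $\bar r_N\bar p_N\to\int\chi$. Let $U,U'$ be jointly Gaussian and centred, with variance $N$ and correlation $\varrho$. Then
\[
\frac{\E[\varphi(U)\varphi(U')]}{\bar p_N^2}=\Upsilon_1\e^{b^2N\varrho},\qquad\frac{\E[\varphi(U)\e^{bU'-b^2N/2}]}{\bar p_N}=\Upsilon_2\e^{b^2N\varrho}.
\]
Here $\Upsilon_i\le CN$ for all $\varrho$, $\Upsilon_i\le C$ for $|\varrho|\le1/2$, and $\Upsilon_i\to1$ uniformly for $|\varrho|\le N^{-2/3}$.
\end{lemma}

We also use two facts about the SK model. If $2b^2a_2^2<1$, then $L^0_b$ converges in law to $\Lambda$ \cite{ALR}. (The diagonal couplings, which are absent in \cite{ALR}, add the term $b^2a_2^2$ to the variance.) If $2b^2a_2^2>1$, then $\lim_NN^{-1}\E\log L_b^0<0$ \cite{Com}.

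\begin{proof}[Proof of Proposition \ref{trap}(iii)]
By \eqref{pz}, \eqref{lim} and the two lemmata,
\[
\bar r_N\psi_N(1)=(\KK+o(1))\,p_N/\bar p_N\quad\text{almost surely}.
\]
It remains to show that $p_N/\bar p_N$ converges in law to $\Lambda$.

For every $s>0$, $L^h_s$ has the law of a conditional expectation of $L^1_s$. Jensen's inequality therefore gives
\begin{equation}\label{jen}
\E\log L^h_s\ge\E\log L^1_s=o(N)\qquad\text{for }s\le\beta_c .
\end{equation}
With $h=0$ and $s=\beta_c$, this forces $2\beta_c^2a_2^2\le1$. Hence $b^2\xi''(0)=2b^2a_2^2<1$. Choose $\epsilon\in(0,1/2)$ such that $s_0=b^2(a_2^2+\epsilon)<1/2$. Since $\sqrt NR$ is sub-Gaussian with variance one under $G_0^{\otimes2}$,
\begin{equation}\label{subg}
\sup_NG_0^{\otimes2}\big((NR^2)^k\e^{s_0NR^2}\big)<\infty\qquad\text{for every }k\ge0.
\end{equation}

\emph{The interpolation.} Let $\varphi_h$ be the convolution of $\varphi$ with the centred Gaussian law of variance $(1-h)N\tilde\xi(1)$. Set
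\[
M^h=G_0\big(\varphi_h(H^h)\big)/\bar p_N,\qquad\text{so that }M^1=p_N/\bar p_N .
\]
Fix $\lambda>0$ and differentiate $\E\e^{-\lambda M^h}$ by Gaussian integration by parts. The terms containing $\varphi_h''$ cancel against $\partial_h\varphi_h=-\frac12N\tilde\xi(1)\varphi_h''$. What remains is
\begin{equation}\label{der}
\frac d{dh}\E\e^{-\lambda M^h}=\frac{\lambda^2}{2\bar p_N^2}\,\E\Big[\e^{-\lambda M^h}G_0^{\otimes2}\Big(N\tilde\xi(R)\,\varphi_h'(H^h(\s))\,\varphi_h'(H^h(\tau))\Big)\Big].
\end{equation}
We have $|\varphi_h'|\le\beta\varphi_h$ and $|\tilde\xi(R)|\le|R|^3$. We split the pairs $(\s,\tau)$ according to whether $|R|\le\epsilon$.

For $|R|\le\epsilon$, drop the factor $\e^{-\lambda M^h}$ and apply Lemma \ref{two} with $\varrho=\xi_h(R)$. Since $b^2\xi_h(R)\le s_0R^2$, these pairs contribute at most
\[
C\,G_0^{\otimes2}\big(N|R|^3\e^{s_0NR^2}\big)\le CN^{-1/2},
\]
by \eqref{subg}.

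For $|R|>\epsilon$, the second moment may be exponentially large, and we use the localisation. The random variable inside the expectation in \eqref{der}, restricted to these pairs and divided by $\bar p_N^2$, is at most $CN(M^h)^2\e^{-\lambda M^h}\le CN$. On the other hand, $\varphi(x)\le\e^{b(x-u)}$ gives
\[
\varphi_h(H^h)/\bar p_N\le C\sqrt N\,w_b^h .
\]
So outside the exceptional event of Proposition \ref{overlap}(ii), the same variable is at most $CN^2\e^{-cN}$. These pairs therefore contribute at most $CN^2\e^{-cN}$.

Both bounds are uniform in $h$. Integrating \eqref{der}, we obtain
\begin{equation}\label{comp}
\big|\E\e^{-\lambda M^1}-\E\e^{-\lambda M^0}\big|\le CN^{-1/2}.
\end{equation}

\emph{The reference model.} Apply Lemma \ref{two} with $\varrho=a_2^2R^2$. It gives
\[
\E\big[(M^0-L^0_b)^2\big]=G_0^{\otimes2}\big((\Upsilon_1-2\Upsilon_2+1)\,\e^{b^2a_2^2NR^2}\big).
\]
On $\{NR^2\le N^{1/3}\}$, the bracket tends to zero uniformly. The complement contributes at most $CN\cdot N^{-4/3}$, by \eqref{subg} with $k=4$. Hence $M^0-L_b^0\to0$ in $L^2$, and $M^0$ converges in law to $\Lambda$. By \eqref{comp}, so does $M^1$.
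\end{proof}

\section{Proofs of the auxiliary lemmata}\label{s5}

\begin{proof}[Proof of Lemma \ref{reg}]
Expand $H(\s)=\sum_{|A|\le p_*}\hat H_A\s_A$, where $\s_A=\prod_{i\in A}\s_i$. The coefficients are independent centred Gaussians. Their variances depend only on $|A|$ and sum to $N$. Hence
\[
\sum_{A\supset A_0}\mathrm{Var}\,\hat H_A\le CN^{1-|A_0|}.
\]
Moreover, $d_i=-2\sum_{A\ni i}\hat H_A\s_A$ and $d_{ij}=4\sum_{A\ni i,j}\hat H_A\s_A$ for $i\ne j$.

Fix $\s$. For $i\ne j$, the covariance of $d_i$ and $d_j$ is a constant $c_N\in[0,C/N]$. The variance of $d_i$ is $2N(1-\xi(1-2/N))$. So we can write
\begin{equation}\label{rep}
d_i(\s)=\sqrt{c_N}\,n_0+s_Nn_i,\qquad s_N^2\to4\xi'(1),
\end{equation}
with $n_0,\dots,n_N$ independent standard Gaussians. The covariance matrix of $(d_i)$ thus has trace at most $CN$ and norm at most $C$. The covariance of $d_{ij}$ and $d_{kl}$ is at most $CN^{1-|\{i,j,k,l\}|}$. The covariance matrix of $(d_{ij})$ therefore has trace at most $CN$ and row sums at most $C/N$.

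By Gaussian concentration, the first two bounds in \eqref{r1} fail with probability at most $\e^{-2N}$ if $C_0$ is large. For unit vectors $x,y$, the variable $\sum x_iy_jd_{ij}$ has variance at most $C/N$. A union bound over $1/4$-nets of the sphere, of size $9^N$, gives the same estimate for the third bound.

For \eqref{r2}, take $\eta_m=1/(400m)$. Each set in \eqref{r2} is contained in a union of at most $m$ intervals of length $4\eta_m$, centred at points of $\eta_m\Z\cap[-m-1,m+1]$. The number of such unions does not depend on $N$. Given $n_0$, the $d_i$ are independent with densities bounded by $1$. So the probability that more than half of them lie in a given union is at most $2^N100^{-N/2}=5^{-N}$.

Sum these bounds over the $2^N$ configurations and apply the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{conc}]
Put $\tilde f(y)=f(y)-\e^{by}f(-y)$ and $\Delta_i(\s)=N|D(\s^i)-D(\s)|$. By Taylor's formula,
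\[
\Delta_i\le C+\Big|\sum_j\tilde f'(d_j)d_{ij}\Big|+C\sum_jd_{ij}^2 .
\]
By \eqref{r1} and the Cauchy--Schwarz inequality, $\sum_i\Delta_i\le CN$.

Let $m(s)=G_b(\e^{sND})$. Substituting $\s\mapsto\s^i$ in the terms that contain $\e^{bd_i}f(-d_i)$, we get
\[
m'(s)=\sum_iG_b\Big(f(d_i)\big(\e^{sND(\s)}-\e^{sND(\s^i)}\big)\Big).
\]
Use $|\e^x-\e^y|\le\frac12|x-y|(\e^x+\e^y)$, and make the same substitution once more. As $\Delta_i(\s^i)=\Delta_i(\s)$, this yields
\[
|m'(s)|\le\frac{|s|}2\sum_iG_b\Big(\big(|f(d_i)|+\e^{bd_i}|f(-d_i)|\big)\Delta_i\,\e^{sND}\Big)\le C|s|N\,m(s).
\]
Hence $m(s)\le\e^{CNs^2}$, and Chebyshev's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{plant}]
We omit $h$ from the notation. The law of $H^h$ is invariant under coordinatewise sign changes. So for functions of $(L_b,L_{b'})$, the measure $\P_{b'}$ acts as $L_{b'}\,d\P$. Using $\log x\le x-1$,
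\[
\E_{b'}\log L_b-\E_{b'}\log L_{b'}=\E\big[L_{b'}\log(L_b/L_{b'})\big]\le\E[L_b-L_{b'}]=0 .
\]
It thus suffices to show that $\E_{b'}\log L_{b'}\le o(N)$, uniformly in $h$.

Suppose instead that $\E_{b'}\log L_{b'}\ge2\delta N$ along some sequence of pairs $(N,h)$, with $\delta>0$. Gaussian concentration then gives
\[
\P_{b'}(L_{b'}\le\e^{\delta N})\le\exp\big(-\delta^2N/(2b'^2)\big).
\]
On the other hand, fix any $\delta'>0$. By \eqref{jen}, Gaussian concentration and Markov's inequality, $\P(\e^{-\delta'N}\le L_{b'}\le\e^{\delta N})\to1$. Hence, for $N$ large,
\[
\P_{b'}(L_{b'}\le\e^{\delta N})=\E\big[L_{b'};L_{b'}\le\e^{\delta N}\big]\ge\tfrac12\e^{-\delta'N}.
\]
For small $\delta'$ the two bounds contradict each other.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gaussfield}]
Take $h=1$. Under $\P_b$, each variable in \eqref{rep} for $\s=\s_0$ is shifted by $bN(\xi(1-2/N)-1)$, which tends to $-2b\xi'(1)$. Let $f$ be bounded and Lipschitz. Then $\nu_{\s_0}(f)$ is a $CN^{-1/2}$-Lipschitz function of $(n_0,\dots,n_N)$, and its mean tends to $\nu_*(f)$. For every $\delta>0$ and $N$ large, Gaussian concentration gives
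\[
\E\Big[L^1_b\,G_b\big(|\nu_\s(f)-\nu_*(f)|>\delta\big)\Big]=\P_b\big(|\nu_{\s_0}(f)-\nu_*(f)|>\delta\big)\le\e^{-cN}.
\]
Almost surely, $L^1_b=\e^{o(N)}$ and $g(u)=\e^{-o(N)}$. By Markov's inequality and the Borel--Cantelli lemma, the $\mu_N$-mass of $\{|\nu(f)-\nu_*(f)|>\delta\}$ tends to zero almost surely. Apply this to a countable determining family of functions $f$ and to rational $\delta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{two}]
We have $\varphi(x)=\e^{b(x-u)}\chi(x-u)$ with $u=bN$. A Gaussian change of measure gives $\bar p_N=\e^{-b^2N/2}\E\chi(U)$, as well as
\[
\Upsilon_1=\frac{\E[\chi(U+bN\varrho)\chi(U'+bN\varrho)]}{(\E\chi(U))^2},\qquad\Upsilon_2=\frac{\E\chi(U+bN\varrho)}{\E\chi(U)} .
\]
The function $\chi$ is bounded and integrable, so $\sqrt{2\pi N}\,\E\chi(U)\to\int\chi$. This proves the first assertion and the bound $\Upsilon_i\le CN$. For $|\varrho|\le1/2$, the density of $(U,U')$ is at most $C/N$ and that of $U$ is at most $C/\sqrt N$, so $\Upsilon_i\le C$. For $|\varrho|\le N^{-2/3}$, the shift $bN\varrho$ is $o(\sqrt N)$, and dominated convergence gives $\Upsilon_i\to1$.
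\end{proof}

\end{document}
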